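\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\T{\mathbb T}
\def\a{\alpha}\def\g{\gamma}\def\d{\delta}\def\k{\kappa}\def\l{\lambda}
\def\ve{\varepsilon}\def\vt{\theta}\def\pa{\partial}
\def\cL{\mathcal L}\def\O{\Omega}
\def\Im{\operatorname{Im}}\def\diag{\operatorname{diag}}

\begin{document}

\title{Quasi-periodic Jacobi operator with a rough potential on the half-lattice: absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the discrete Schr\"odinger operator with potential $v(\vt+n\a)$. For almost every $\a$, for every $\a$ of bounded type, and for any $p>1$, we prove that if $v$ is small in $W^{1,p}$, then the absolutely continuous spectrum fills $[-2,2]$ up to a set of small measure. In particular, Lipschitz continuity is enough. The range of $p$ is sharp: a generic $v\in W^{1,1}$ gives no absolutely continuous spectrum. The proof treats finite pieces of the potential as perturbations of periodic operators and follows their Jost functions from scale to scale.
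\end{abstract}

\section{Introduction.}

Let $J$ be the quasi-periodic Jacobi operator on $\ell^2(\N)$ given by
\begin{equation}\label{J}
(Jy)_n=y_{n-1}+y_{n+1}+v(\vt+n\a)y_n,\qquad n\ge1,\qquad y_0=0 .
\end{equation}
Here $v$ is a real function on $\T=\R/\Z$, the frequency $\a$ is irrational, and $\vt\in\R$. The transfer matrices are $T_0=1$ and
\begin{equation}\label{T}
T_j(\vt,\l)=S(\vt+j\a,\l)\cdots S(\vt+\a,\l),\qquad
S(\vt,\l)=\begin{pmatrix}\l-v(\vt)&-1\\1&0\end{pmatrix}.
\end{equation}
Let $Z(v)$ be the set of real $\l$ at which the Lyapunov exponent $\lim j^{-1}\int_\T\log\|T_j\|\,d\vt$ vanishes. For continuous $v$ and every $\vt$, the set $Z(v)$ is an essential support of the absolutely continuous (a.c.) spectrum of $J$, see \cite{S1}, \cite{LS}.

For typical $\a$, a small analytic or sufficiently smooth potential leaves most of the a.c.\ spectrum of the free operator intact. A generic continuous potential destroys all of it. The problem is to find how much regularity is needed, and in particular whether one derivative is enough. We solve it in the scale of spaces $W^{1,p}(\T)$ of real absolutely continuous functions with the norm
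$$
\|v\|_{1,p}=\|v\|_{L^\infty}+\|v'\|_{L^p}.
$$
We assume that the partial quotients $a_k$ of the continued fraction of $\a$ satisfy
\begin{equation}\label{freq}
\lim_{b\to\infty}\ \limsup_{n\to\infty}\ \frac1n\sum_{k\le n,\ a_k>b}\log a_k=0 .
\end{equation}
This holds for all $\a$ of bounded type. It holds for almost all $\a$ by the ergodic theorem for the Gauss map.

Our main result is the following.

\begin{theorem}\label{T1}
Let $\a$ satisfy \eqref{freq}, and let $p>1$, $0<\d<1$. There is $\ve>0$ with the following property. If $\|v\|_{1,p}\le\ve$, then there is a compact set $E\subset(-2,2)$ of measure $|E|>4-\d$ such that
\begin{equation}\label{bdd}
\sup\{\|T_j(\vt,\l)\|:\ j\ge0,\ \vt\in\R,\ \l\in E\}<\infty .
\end{equation}
For every $\vt$, the restriction of the spectral measure of $J$ to $E$ is equivalent to the Lebesgue measure on $E$.
\end{theorem}

{\bf Remark.} 1) At small coupling the theorem applies to every Lipschitz function, and also to cusps such as $|\sin\pi\vt|^s$ with any $s>0$.

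2) For such $v$ the equation $h(\vt+\a)-h(\vt)=v(\vt)-\int v$ need not have a bounded solution. We never solve it, and we do not claim that the cocycle is reducible to a constant.

The exponent $p=1$ cannot be included.

\begin{theorem}\label{T2}
Let $\a$ be irrational. There is a dense $G_\d$ subset of $W^{1,1}(\T)$ whose elements $v$ have the following property. For $g=1$ and for almost all $g>0$, the operator \eqref{J} with the potential $gv$ has no a.c.\ spectrum for any $\vt$.
\end{theorem}

{\bf Remark.} 1) Theorem \ref{T2} is a short consequence of \cite{AD} and \cite{DK}. The main work is in Theorem \ref{T1}.

2) We do not determine the spectral type outside $E$, and we do not treat general H\"older potentials of exponent less than one.

Our setup resembles the description of finitely supported perturbations of a periodic Jacobi operator by Iantchenko and Korotyaev \cite{IK}. There the Jost functions have the form $f^\pm=P_1+m_\pm P_2$. The perturbation enters only through the real polynomials $P_1,P_2$, and the background only through the two branches $m_\pm$ of its Titchmarsh--Weyl function. Thus both sheets can be handled together, by algebra with polynomials.

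We work at every length scale $N$, on energy intervals of length $1/N$. A piece of the potential of length about $N$ is placed in front of a periodic background. Its two reflection amplitudes, one on each sheet, are then holomorphic in a complex disc. We follow these amplitudes and their variation in $\vt$. At the next scale the amplitudes are reduced by a new choice of the periodic background. Their variation becomes an exponential sum in $\l$, which is small for most $\l$ by the Hausdorff--Young inequality. This is the only place where $p>1$ is used.

\medskip
{\bf Historical remarks.} Dinaburg and Sinai \cite{DS} proved the existence of a.c.\ spectrum for small analytic potentials with Diophantine frequencies. Eliasson \cite{E} showed that the spectrum is then purely a.c.; see \cite{BJ} for a non-perturbative version. Avila, Fayad and Krikorian \cite{AFK} extended the theorem of Dinaburg and Sinai to all irrational $\a$. Finitely differentiable potentials were treated by Cai, Chavaudret, You and Zhou \cite{CCYZ} and by Cai \cite{C}, who obtained purely a.c.\ spectrum. These papers use KAM schemes and need $v\in C^k$, where $k$ is a large multiple of the Diophantine exponent. We know of no earlier result giving a.c.\ spectrum for general small $C^1$ potentials. In the opposite direction, there is no a.c.\ spectrum if $v$ has a jump (Damanik and Killip \cite{DK}), or if $v$ is a generic continuous function (Avila and Damanik \cite{AD}).

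We borrow several ideas. Renormalization of cocycles by commuting iterates is used in \cite{AK}. Diagonalizing one iterate and passing to the others by commutation is the ``cheap trick'' of \cite{FK}, \cite{AFK}. Control of a renormalization by the $L^p$ norm of a derivative goes back to work on circle maps \cite{KO}. Hausdorff--Young estimates in the energy were used for decaying potentials in \cite{CK}. The final exclusion of energies is of the kind introduced in \cite{BC}.

\medskip
{\bf Plan of the paper.} In Section \ref{S2} we describe the returns of the rotation, introduce the periodic backgrounds, and carry out one change of scale. In Section \ref{S3} we iterate this step and prove Theorems \ref{T1} and \ref{T2}. Section \ref{S4} contains the estimate of the exponential sums used in Section \ref{S2}.

\section{Transfer matrices}\label{S2}

We may assume that $1<p\le2$, and we put
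$$
\k=\frac{p-1}{6p}\in\Big(0,\frac1{12}\Big].
$$
The proof uses an integer $M\ge2$, a large power $K$ of $8$, an initial scale $N_0$, and $\ve\ge\|v\|_{1,p}$. They are chosen in this order. The constants $c,C>0$ and those in $O(\cdot)$ depend only on $\d,p,M$. We always assume that $K$ is large in terms of these constants and that $\ve K^8\le1$.

\subsection{Returns of the rotation.}

Introduce the lattice $\cL=\{(j,j\a-l):j,l\in\Z\}$, which has covolume one. For $\g=(j,x)\in\cL$ with $j\ge0$ we write $T_\g=T_j$. Then
\begin{equation}\label{coc}
T_{\g+\g'}(\vt)=T_{\g'}(\vt+x)T_\g(\vt).
\end{equation}
Put $|(j,x)|_N=\max\{|j|/N,\,N|x|\}$. We call the scale $N$ {\it balanced} if $|\g|_N\ge1/M$ for all nonzero $\g\in\cL$. Let $R=10M$ and
$$
\Theta_N=[-R/N,R/N],\qquad \cL_N=\{(j,x)\in\cL:\ 0\le j\le RN,\ x\in\Theta_N\}.
$$

\begin{lemma}\label{Llat}
Let $N$ be balanced.

i) Every point of $\R^2$ is within $|\cdot|_N$-distance $M$ of $\cL$. Every $|\cdot|_N$-ball of radius $R$ contains at most $C$ points of $\cL$.

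ii) Let $\g=(j,x)\in\cL$, $j\ge0$, and let $\vt_0,\vt_0+x\in\frac12\Theta_N$. Then there are $r\le1+j/N$ and lattice points $(t_0,x_0)=0$, $(t_1,x_1),\dots,(t_r,x_r)=\g$ such that
$$
\g_l:=(t_l-t_{l-1},x_l-x_{l-1})\in\cL_N,\qquad \vt_0+x_l\in\tfrac12\Theta_N .
$$
If $r>1$, then $t_l-t_{l-1}\ge N$ for all $l$.
\end{lemma}

{\bf Proof.} i) The unit ball has area $4$. By Minkowski's second theorem the product of the successive minima is at most $1$. So $\cL$ contains two independent vectors of norm at most $M$, which gives the first claim. The second holds because the lattice points are $1/M$-separated.

ii) If $j\le RN$, take $r=1$. Otherwise let $r-1$ be the largest $l$ with $(3l+2)MN\le j$. For $1\le l<r$ choose $(t_l,x_l)$ within distance $M$ of $(3lMN,-\vt_0)$. Then $MN\le t_l-t_{l-1}\le6MN$ for $1\le l\le r$, and the claims follow. \hfill$\Box$

\begin{lemma}\label{Lfreq}
Let $\a$ satisfy \eqref{freq} and let $\eta>0$. If $M$ is large enough, then for all large $t$ at most $\eta t$ of the scales $8^i$, $0\le i\le t$, are not balanced.
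\end{lemma}

{\bf Proof.} Let $q_k$ be the denominators of the convergents of $\a$. If $N\ge1$ is not balanced, then ${\rm dist}(j\a,\Z)<1/(MN)$ for some $1\le j<N/M$. Choose $k$ with $q_k\le j<q_{k+1}$. Since ${\rm dist}(j\a,\Z)>1/(2q_{k+1})$, we get
$$
Mq_k<N<2q_{k+1}/M .
$$
This forces $a_{k+1}+1>M^2/2$. For a given $k$ it allows at most $1+\log_8(a_{k+1}+1)$ powers $N$ of $8$. Finally, $q_k\le8^t$ implies $k\le6t+1$. Now apply \eqref{freq}. \hfill$\Box$

\subsection{Periodic backgrounds, Jost functions.}

Put $Y_j=T_j^{-1}\pa_\vt T_j$, and write $Y_\g=Y_j$ for $\g=(j,x)$. Differentiating \eqref{T}, we obtain
\begin{equation}\label{der}
T_j^{-1}\pa_\l T_j=\sum_{i=0}^{j-1}T_i^{-1}\mathcal NT_i,\qquad
Y_j=-\sum_{i=0}^{j-1}v'(\vt+(i+1)\a)\,T_i^{-1}\mathcal NT_i,
\end{equation}
where $\mathcal N=\left(\begin{smallmatrix}0&0\\-1&0\end{smallmatrix}\right)$. We use the notation
$$
\langle h\rangle_N=\Big(N\int_{\Theta_N}|h(\vt)|^pd\vt\Big)^{1/p},\qquad
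w_N(\vt)=\frac1N\sum_{i=1}^{RN}|v'(\vt+i\a)| .
$$

Let $\mathcal U$ be the complex $\d/16$-neighbourhood of $[-2+\d/8,2-\d/8]$. On $\mathcal U$ the free Weyl functions $m^0_\pm=(\l\pm i\sqrt{4-\l^2})/2$ are holomorphic. Put $c_0=\frac14\inf_{\mathcal U}|m_+^0-m_-^0|>0$. Below, $I$ is a closed subinterval of $[-2+\d/8,2-\d/8]$ of length $1/N\le\d/16$, and $\O_I\subset\mathcal U$ is the concentric open disc of radius $1/N$.

\begin{definition}
A background on $I$ is a matrix function
$$
B=\begin{pmatrix}m_+&m_-\\1&1\end{pmatrix},
$$
where $m_\pm$ are holomorphic in $\O_I$, $m_-(\l)=\overline{m_+(\bar\l)}$ and $|m_\pm-m^0_\pm|\le c_0$.
\end{definition}

The norms of $B$ and $B^{-1}$ are bounded in terms of $\d$, and $\Im m_+\ge c_0$ on $I$. In our construction $m_\pm$ will always be the two branches of the Weyl function of a periodic operator. Put
$$
U_\g(\vt,\l)=B^{-1}T_\g(\vt,\l)B,\qquad [U]=\max\{|U_{12}|,|U_{21}|\}.
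$$
For real $\l$ we have $U_\g\in SU(1,1)$. If $j$ sites of our potential are placed in front of the periodic operator, the Jost solutions are given by $(f_1^\pm,f_0^\pm)^\top=T_j^{-1}(m_\pm,1)^\top$. They have the form $P_1+m_\pm P_2$, as in \cite{IK}. The off-diagonal entries of $U_\g$ are the reflection amplitudes
$$
\pm\frac{f_1^\pm-m_\pm f_0^\pm}{m_+-m_-}.
$$
We measure these amplitudes and their variation in $\vt$ by
\begin{gather}
A(I)=\max_{\g\in\cL_N}\ \sup_{\vt\in\Theta_N,\ \l\in\O_I}[U_\g(\vt,\l)],\qquad
D(I)=\max_{\g\in\cL_N}\Big\langle\sup_{\l\in\O_I}\frac{[B^{-1}Y_\g B]}N\Big\rangle_N,\label{AD}\\
X(I)=A(I)+K^4D(I).\nonumber
\end{gather}

In Lemma \ref{Lbound} we fix a constant $C_0$, depending only on $\d$, and verify the following condition:
\begin{equation}\label{H}
\|T_j(\vt,\l)\|\le C_0\quad\text{for all }\vt\in\R,\ \l\in I,\ 0\le j\le RN .
\end{equation}

\begin{lemma}\label{Lbasic}
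Let $N$ be balanced and let \eqref{H} hold.

i) For $\l\in\O_I$ and $j\le RN$ we have
\begin{equation}\label{apr}
\|T_j\|\le C,\qquad\|Y_j\|\le C\sum_{i=1}^j|v'(\vt+i\a)|\le CNw_N(\vt),\qquad\langle w_N\rangle_N\le C\ve .
\end{equation}

ii) Let $B$ be a background with $A=A(I)\le K^{-2}$. Let $\g=(j,x)\in\cL_N$, $\vt\in\Theta_N$, $U=U_\g(\vt,\cdot)$ and $u=U_{11}$. In the concentric disc $\frac34\O_I$ we have
\begin{equation}\label{u1}
\begin{gathered}
c\le|u|\le C,\qquad U=\diag(u,1/u)+O(A),\\
\|\pa_\l U\|\le CN,\qquad |\pa_\l^2\log u|\le CN^2 .
\end{gathered}
\end{equation}
On $I$ we have $\|U\|\le1+2A$. If $j\ge N$, then on $I$
\begin{equation}\label{u2}
\pa_\l\log u=-i\sigma+O(NA),\qquad cN\le\sigma\le CN .
\end{equation}
\end{lemma}

{\bf Proof.} i) Let $\l_0$ be the centre of $I$. Variation of constants gives $\|T_j(\vt,\l)\|\le C_0(1+C_0|\l-\l_0|)^j\le C$. The bound on $Y_j$ follows from \eqref{der}. By Lemma \ref{Llat} i), the intervals $\Theta_N+i\a$, $1\le i\le RN$, cover each point of $\T$ at most $C$ times. Together with H\"older's inequality this gives the bound on $w_N$.

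ii) The relations \eqref{u1} follow from i), $\det U=1$ and the Cauchy estimates. For $U\in SU(1,1)$ we have $\|U\|=|u|+[U]\le1+2[U]$.

Put $V=B^{-1}\pa_\l B=O(N)$. Then
$$
U^{-1}\pa_\l U=B^{-1}(T_j^{-1}\pa_\l T_j)B+V-U^{-1}VU .
$$
The $(1,1)$ entry of the left side is $\pa_\l\log u+O(NA)$. The diagonal entries of $V-U^{-1}VU$ are $O(NA)$.

For real $\l$ write $T_i(m_+,1)^\top=(y_{i+1},y_i)^\top=:z_i$. The $(1,1)$ entry of $B^{-1}T_i^{-1}\mathcal NT_iB$ equals
$$
\frac{\det(\mathcal Nz_i,\bar z_i)}{\det(z_i,\bar z_i)}=\frac{|y_{i+1}|^2}{2\sqrt{-1}\,\Im m_+}.
$$
By \eqref{der}, the first relation in \eqref{u2} holds with $\sigma=(2\Im m_+)^{-1}\sum_{i=1}^j|y_i|^2$. Since $c\le\|z_i\|\le C$, we get $cj\le\sigma\le Cj$. \hfill$\Box$

\subsection{Change of scale.}

In this subsection $N$ and $N'=GN$ are balanced powers of $8$, with $G\ge K$. We divide $I$ into $G$ intervals $I'$ of length $1/N'$, called the children of $I$. The quantities $A',D',X'$ of a child are defined by \eqref{AD} with $N'$ in place of $N$. We assume that $I$ carries a background $B$ and that
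\begin{equation}\label{hyp}
|m_\pm-m_\pm^0|\le c_0/2,\qquad G^2A\le1,\qquad\text{\eqref{H} holds with $N'$ in place of $N$.}
\end{equation}
Then \eqref{apr} is available both at the scale $N$ on $\O_I$ and at the scale $N'$ on each $\O_{I'}$.

\begin{proposition}\label{P}
Under the assumptions \eqref{hyp}, each child $I'$ carries a background $B'$ such that $\|B'-B\|\le CG^{1/2}A$ on $\O_{I'}$ and
\begin{equation}\label{crude}
X'\le G^2X .
\end{equation}
If $G\le K^2$, then all children, except a proportion at most $CK^{-\k}$ of them, satisfy
\begin{equation}\label{gain}
X'\le G^{-\k/2}X .
\end{equation}
\end{proposition}

We need some notation. For each $\g\in\cL_{N'}$ fix the decomposition of Lemma \ref{Llat} ii) at the scale $N$, with $\vt_0=0$. It has $r\le1+RG$ steps, and $\vt+x_l\in\Theta_N$ for all $\vt\in\Theta_{N'}$. Put
$$
U_l=U_{\g_l}(\vt+x_{l-1},\l),\qquad u_l=(U_l)_{11},\qquad\pi_l=u_1\cdots u_l,\qquad\pi_0=1 .
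$$
Let $\beta_l^+$ and $\beta_l^-$ be the $(1,2)$ and $(2,1)$ entries of $N^{-1}B^{-1}Y_{\g_l}(\vt+x_{l-1},\l)B$. Define
\begin{equation}\label{Phi}
\Phi_\g^\pm(\vt,\l)=\frac1G\sum_{l=1}^r\pi_{l-1}^{\mp2}\beta_l^\pm,\qquad
s_l(\vt)=\max_\pm\sup_{\l\in\O_I}|\beta_l^\pm| .
\end{equation}
We postpone the proof of the next lemma to Section \ref{S4}.

\begin{lemma}\label{Lsum}
For every $\g\in\cL_{N'}$ and almost every $\vt\in\Theta_{N'}$,
$$
\frac1G\sum_{I'}\ \sup_{\l\in\O_{I'}}|\Phi_\g^\pm(\vt,\l)|^p\le CG^{-2p\k}\cdot\frac1G\sum_{l=1}^rs_l(\vt)^p .
$$
\end{lemma}

{\bf Proof of Proposition \ref{P}.} {\it Step 1: the background is kept.} Let $\l\in\O_{I'}$. Comparing $\l$ with the centre of $I'$ and using Lemma \ref{Lbasic} ii), we see that $U_l$ and $\diag(u_l,1/u_l)$ have norms at most $1+C/G$. Since $r\le CG$, a telescoping sum gives
\begin{equation}\label{prod}
U_l\cdots U_1=\diag(\pi_l,1/\pi_l)+O(GA),\qquad|\pi_l|^{\pm1}\le C .
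\end{equation}
By \eqref{coc},
$$
Y_\g(\vt)=\sum_{l=1}^rT_{t_{l-1}}(\vt)^{-1}Y_{\g_l}(\vt+x_{l-1})T_{t_{l-1}}(\vt).
$$
We conjugate by $B$ and use \eqref{prod} and \eqref{apr}. This yields
\begin{equation}\label{Y}
[B^{-1}Y_\g B]/N'\le\max_\pm|\Phi_\g^\pm|+CGA\,w_{N'}(\vt).
\end{equation}

The scale $N'$ is balanced, so the intervals $\Theta_{N'}+x_{l-1}\subset\Theta_N$ cover each point at most $C$ times. Also, $\cL_N$ has at most $C$ elements. Hence
\begin{equation}\label{tile}
N'\int_{\Theta_{N'}}\frac1G\sum_{l=1}^rs_l^p\,d\vt\le CD^p .
\end{equation}
Put $\phi(I')=\max_{\g,\pm}\langle\sup_{\O_{I'}}|\Phi^\pm_\g|\rangle_{N'}$. By \eqref{prod}, \eqref{tile} and H\"older's inequality, $\phi(I')\le CD$. Thus the choice $B'=B$ gives
$$
A'\le CGA,\qquad D'\le2\phi(I')+C\ve GA\le CD+C\ve GA .
$$
Therefore $X'\le CGX\le G^2X$. We use this choice for all children if $G>K^2$, and otherwise for the children excluded below. From now on $G\le K^2$.

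{\it Step 2: exclusion of children.} Lemma \ref{Lsum} and \eqref{tile} give $G^{-1}\sum_{I'}\phi(I')^p\le CG^{-2p\k}D^p$. So, outside a proportion $CG^{-p\k}$ of the children,
\begin{equation}\label{ex1}
\phi(I')\le G^{-\k}D .
\end{equation}

By Lemma \ref{Llat} i) there is $\g_*=(q,x_*)\in\cL_N$ with $q\ge N$. Let $u_*$ be the $(1,1)$ entry of $U_{\g_*}(0,\l)$. By \eqref{u2}, the function $\arg u_*$ is monotone on $I$, and its derivative has modulus between $cN$ and $CN$. Hence at most $CG^{1/2}$ children have $|\sin\arg u_*|\le G^{-1/2}$ at their centre. We exclude them too. Since $|u-1/u|\ge2|\sin\arg u|$, and $u_*^{\pm1}$ vary by $O(1/G)$ on $\O_{I'}$, the remaining children satisfy
\begin{equation}\label{ex2}
|u_*-1/u_*|\ge G^{-1/2}\quad\text{on }\O_{I'} .
\end{equation}
In total we have excluded a proportion at most $CK^{-\k}$.

{\it Step 3: the new background.} Let $I'$ satisfy \eqref{ex1} and \eqref{ex2}, and put $U=U_{\g_*}(0,\l)$. The vector $(1,h)^\top$ is an eigenvector of $U$ if and only if
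$$
U_{12}h^2+(U_{11}-U_{22})h-U_{21}=0 .
$$
By \eqref{ex2} and $A\le G^{-2}$, this equation has a root $h=O(G^{1/2}A)$ that is holomorphic in $\O_{I'}$. In the same way there is an eigenvector $(\tilde h,1)^\top$ with $\tilde h=O(G^{1/2}A)$. The two eigenvalues differ by at least $cG^{-1/2}$.

Thus $T_q(0,\l)$ has holomorphic eigenvectors $(m'_\pm,1)^\top$ with $m_\pm'=m_\pm+O(G^{1/2}A)$. The functions $m'_\pm$ are the two branches of the Weyl function of the $q$-periodic operator with monodromy matrix $T_q(0,\l)$. This matrix is real for real $\l$, so $m'_-(\l)=\overline{m'_+(\bar\l)}$. Hence $m'_\pm$ define a background $B'$ on $I'$.

Put $\hat U_\g=B'^{-1}T_\g B'$. For $\g\in\cL_N$, $\vt\in\Theta_N$ and $\l\in\O_{I'}$ we have
$$
[\hat U_\g]\le CG^{1/2}A,\qquad [B'^{-1}Y_\g B']\le[B^{-1}Y_\g B]+CG^{1/2}A\|Y_\g\| .
$$
We integrate the identity $\pa_\vt\hat U_\g=\hat U_\g\,B'^{-1}Y_\g B'$ and use \eqref{apr}. With $e=D+\ve G^{1/2}A$, this gives
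\begin{equation}\label{var}
[\hat U_\g(\vt)-\hat U_\g(0)]\le Ce,\qquad\|\hat U_\g(\vt)-\hat U_\g(0)\|\le C\ve .
\end{equation}

The matrix $\Lambda=\hat U_{\g_*}(0)$ is diagonal. For $\g=(j,x)\in\cL_N$, formula \eqref{coc} gives $\hat U_\g(x_*)\Lambda=\hat U_{\g_*}(x)\hat U_\g(0)$. Therefore
$$
\hat U_\g(0)\Lambda-\Lambda\hat U_\g(0)=\big(\hat U_{\g_*}(x)-\Lambda\big)\hat U_\g(0)-\big(\hat U_\g(x_*)-\hat U_\g(0)\big)\Lambda .
$$
By \eqref{var}, the off-diagonal entries of the right side are at most $Ce+C\ve G^{1/2}A\le Ce$. Those of the left side are the off-diagonal entries of $\hat U_\g(0)$, multiplied by $\pm(\Lambda_{11}-\Lambda_{22})$. Using \eqref{var} once more, we obtain
$$
[\hat U_\g(\vt)]\le CG^{1/2}e\qquad\text{for all }\g\in\cL_N,\ \vt\in\Theta_N,\ \l\in\O_{I'} .
$$
These matrices and their diagonal parts have norms at most $1+C/G$, because $G^{1/2}A\le1/G$. A product of $r\le CG$ of them therefore has off-diagonal entries at most $CG^{3/2}e$. Hence
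$$
A'\le CG^{3/2}D+C\ve G^2A .
$$

Replacing $B$ by $B'$ changes the left side of \eqref{Y} by at most $CG^{1/2}Aw_{N'}$. So \eqref{ex1} gives
$$
D'\le2G^{-\k}D+C\ve GA .
$$
Since $K\le G\le K^2$ and $\ve K^8\le1$, we conclude that
$$
X'\le\big(CK^{-1}+2G^{-\k}+C\ve K^6\big)X\le\big(CG^{-1/2}+2G^{-\k}\big)X\le G^{-\k/2}X .
$$
This proves \eqref{gain}, and hence also \eqref{crude} for these children. \hfill$\Box$

\section{Absolutely continuous spectrum}\label{S3}

\subsection{Preliminaries.}

Put $\eta=\k/48$. We fix $M$ by Lemma \ref{Lfreq}, then $K$, and then a balanced power $N_0\ge16/\d$ of $8$. The constants $C_1,C_2,\dots$ may depend on $\a,K,N_0$ as well, but not on $\ve$.

Let $N_{n+1}$ be the least balanced power of $8$ with $N_{n+1}\ge KN_n$, and put $G_n=N_{n+1}/N_n$. Call the step $n$ {\it long} if $G_n>K^2$. Let $\Pi_n$ be the product of the $G_i$ over the long steps $i<n$.

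All powers of $8$ in $[KN_i,N_{i+1})$ are unbalanced, and for a long step there are at least $\frac12\log_8G_i$ of them. So Lemma \ref{Lfreq} gives $\Pi_n\le C_1N_n^{2\eta}$. Since $G_n\le K^2\Pi_{n+1}\le C_1K^2(G_nN_n)^{2\eta}$, we have
\begin{equation}\label{scales}
\Pi_n\le C_1N_n^{2\eta},\qquad G_n\le C_2N_n^{3\eta}.
\end{equation}

The intervals of generation $0$ are the intervals $[k/N_0,(k+1)/N_0]$, $k\in\Z$, contained in $[-2+\d/8,2-\d/8]$. Their total length is at least $4-\d/2$. We give them the free background $m^0_\pm$. It diagonalizes the free transfer matrices, so these intervals satisfy $X\le C_3\ve$.

An interval $I$ of generation $n$ is called {\it admissible} if
\begin{equation}\label{adm}
X(I)\le\ve^{1/2}N_n^{-\k/4}.
\end{equation}
For small $\ve$ all intervals of generation $0$ are admissible. The intervals of generation $n+1$ are the children of the admissible intervals of generation $n$, with the backgrounds given by Proposition \ref{P}. The next lemma shows that this induction is legitimate.

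\begin{lemma}\label{Lbound}
There is $C_0$, depending only on $\d$, such that the following holds for small $\ve$. Every admissible interval of generation $n$ satisfies \eqref{hyp} with $N=N_n$ and $N'=N_{n+1}$.
\end{lemma}

{\bf Proof.} We use induction on $n$. Let $I_0\supset\dots\supset I_n$ be admissible, with backgrounds $B_i$ and $A_i=A(I_i)$. By \eqref{scales} and \eqref{adm},
\begin{equation}\label{small}
\sum_{i\le n}G_i^2A_i\le C_2^2\ve^{1/2}\sum_{i\ge0}N_i^{-\k/8}\le C_4\ve^{1/2}.
\end{equation}
By the induction hypothesis and Proposition \ref{P}, $\|B_{i+1}-B_i\|\le CG_i^{1/2}A_i$ for $i<n$. For small $\ve$ the first two conditions in \eqref{hyp} follow.

Let $\l\in I_n$ and $i\le n$. Suppose that $\g=(j,x)\in\cL$, $0\le j\le2RN_{i+1}$, and that $\vt,\vt+x\in\frac12\Theta_{N_i}$. By Lemma \ref{Llat} ii), the matrix $B_i^{-1}T_\g(\vt)B_i$ is a product of at most $CG_i$ elements of $SU(1,1)$, each of norm at most $1+2A_i$. Thus
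\begin{equation}\label{pass}
\|B_i^{-1}T_\g(\vt)^{\pm1}B_i\|\le e^{CG_iA_i}.
\end{equation}

Now let $\vt\in\R$ be arbitrary. By Lemma \ref{Llat} i), for each $i\le n$ there is $(t_i,x_i)\in\cL$ with
$$
2MN_i\le t_i\le4MN_i,\qquad|\vt+x_i|\le M/N_i .
$$
The times $t_i$ increase, and \eqref{pass} applies to the passage from $t_i$ to $t_{i+1}$. The change from $B_i$ to $B_{i+1}$ costs a factor $\|B_{i+1}^{-1}B_i\|\le e^{CG_iA_i}$. Hence
$$
\|T_{t_n}(\vt)\|\le\|B_n\|\,\|B_0^{-1}\|\,\|T_{t_0}(\vt)\|\exp\Big(C\sum_{i<n}G_iA_i\Big).
$$
For small $\ve$ the exponential is at most $2$ by \eqref{small}, and $T_{t_0}$ is within distance $1$ of the free transfer matrix. So the right side is bounded in terms of $\d$ alone.

Let $0\le j\le RN_{n+1}$, and let $t_n'$ be the time constructed in the same way for $\vt+j\a$. Then
$$
T_j(\vt)=T_{t_n'}(\vt+j\a)^{-1}\,W\,T_{t_n}(\vt),
$$
where $W$ is the transfer matrix from the time $t_n$ to the time $j+t_n'$ along the orbit of $\vt$. At both times the orbit lies in $\frac12\Theta_{N_n}$ modulo $1$. So \eqref{pass} applies to $W$ or to $W^{-1}$. Inversion preserves the norm in $SL(2,\R)$. Therefore all three factors are bounded in terms of $\d$ alone, which defines $C_0$. \hfill$\Box$

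\subsection{Proof of Theorem \ref{T1}.}

Let $E_n$ be the union of the admissible intervals of generation $n$, and put $E=\bigcap_nE_n$. This set is compact, and Lemma \ref{Lbound} gives \eqref{bdd}. On a set where the transfer matrices are bounded, the spectral measure has no singular part and has an almost everywhere positive density \cite{S2}. It remains to estimate $|E_0\setminus E|$.

Call a child {\it exceptional} if it arises in a step that is not long and does not satisfy \eqref{gain}. For $\l\in E_0$ let $\nu_n(\l)$ be the number of exceptional intervals of generations at most $n$ that contain $\l$. We ignore the countably many endpoints. By Proposition \ref{P}, exceptional children fill a proportion at most $CK^{-\k}$ of their parent. Since $K$ is large,
\begin{equation}\label{mom}
\int_{E_0}e^{\nu_n(\l)}d\l\le4(1+2CK^{-\k})^n\le4e^{\k n/100}.
\end{equation}

A long step, or a step to an exceptional child, multiplies $X$ by at most $G^2\le G^{-\k/2}G^3$. For an exceptional child $G^3\le K^6$. Every other step multiplies $X$ by at most $G^{-\k/2}$. So if $I$ has generation $n$ and $\l\in I$, then by \eqref{scales}
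$$
X(I)\le C_3\ve\,(N_n/N_0)^{-\k/2}\,\Pi_n^3\,K^{6\nu_n(\l)}\le C_5\,\ve N_n^{-3\k/8}K^{6\nu_n(\l)} .
$$
If $I$ is not admissible, this and $N_n\ge K^n$ give
$$
\nu_n(\l)\ge\frac{\k n}{48}+H,\qquad H=\frac16\log_K\frac1{C_5\ve^{1/2}} .
$$
By \eqref{mom} and Chebyshev's inequality, $|E_{n-1}\setminus E_n|\le4e^{-H}e^{-\k n/100}$. As $\ve\to0$ we have $H\to\infty$. Summing over $n$, we get $|E_0\setminus E|<\d/2$ for small $\ve$. Thus $|E|>4-\d$. \hfill$\Box$

\subsection{Proof of Theorem \ref{T2}.}

We use two known facts, valid for every irrational $\a$.

\begin{enumerate}
\item[(I)] If a function $w$ on $\T$ is continuous except for one jump, then $|Z(w)|=0$, see \cite{DK}.
\item[(II)] If real functions $w_n$ are uniformly bounded and $w_n\to w$ in $L^1(\T)$, then $\limsup|Z(w_n)|\le|Z(w)|$, see \cite{AD}.
\end{enumerate}

Put $\mathcal M(w)=|Z(w)|+\int_0^\infty|Z(gw)|e^{-g}dg$. Since $|Z(w)|\le4+2\|w\|_{L^\infty}$, Fatou's lemma shows that $\mathcal M$ also has property (II). Hence the sets $\mathcal O_k=\{v\in W^{1,1}:\mathcal M(v)<1/k\}$ are open.

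We show that they are dense. Let $s(\vt)$ be the fractional part of $\vt$. Choose continuous piecewise linear functions $s_n$ on $\T$ with $s_n\to s$ in $L^1$ and $\|s_n\|_{1,1}\le3$. Let $v\in W^{1,1}$ and $t>0$. By (I), $\mathcal M(v+ts)=0$. By (II), $v+ts_n\in\mathcal O_k$ for large $n$. This function is within $3t$ of $v$.

So $\bigcap_k\mathcal O_k$ is a dense $G_\d$ set on which $\mathcal M=0$. For continuous $w$, the equality $|Z(w)|=0$ excludes a.c.\ spectrum for every $\vt$. \hfill$\Box$

\section{Estimate of the exponential sums.}\label{S4}

In this section we prove Lemma \ref{Lsum}. Fix $\g$, the sign, and a point $\vt$ at which all $s_l$ are finite. Write $G=Q^3$, where $Q$ is an integer. Divide $I$ into $Q^2$ intervals $W$ of length $Q/N'$, each consisting of $Q$ children. It is enough to prove that for each $W$
\begin{equation}\label{goal}
\frac1Q\sum_{I'\subset W}\sup_{\O_{I'}}|\Phi_\g^\pm|^p\le CQ^{1-p}\cdot\frac1G\sum_ls_l^p ,
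\end{equation}
because $Q^{1-p}=G^{-2p\k}$.

Let $\l_W$ be the centre of $W$, and put $\mu=\l-\l_W$. Consider the rectangle
$$
W^*=\{\l:\ {\rm dist}({\rm Re}\,\l,W)\le2/N',\ \ |\Im\l|\le2/N'\}\subset\tfrac34\O_I .
$$
On $W^*$ we have $|\mu|\le C/(Q^2N)$. The Cauchy estimate gives
$$
\beta_l^\pm(\l)=\beta_l^\pm(\l_W)+O(s_l/Q^2).
$$
We apply \eqref{u1} and \eqref{u2} to each factor of $\pi_l$. For $0\le l<r$ this gives
$$
\pi_l(\l)=\pi_l(\l_W)\exp\big(-i\tau_l\mu+O(GNA|\mu|+GN^2|\mu|^2)\big),
$$
where the $\tau_l$ are real, $\tau_0=0$ and $cN\le\tau_l-\tau_{l-1}\le CN$. Since $A\le G^{-2}$, the error in the exponent is $O(1/Q)$. Moreover, $|\pi_l(\l_W)|^{\pm1}\le C$ by \eqref{prod}, and $|\tau_l\Im\mu|\le C$ on $W^*$. Substituting in \eqref{Phi}, we obtain on $W^*$
\begin{equation}\label{frozen}
\Phi^\pm_\g=\frac{\Psi(\mu)}G+O\Big(\frac1{QG}\sum_ls_l\Big),\qquad
\Psi(\mu)=\sum_{l=1}^rc_le^{\pm2i\tau_{l-1}\mu},\qquad|c_l|\le Cs_l .
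\end{equation}
By H\"older's inequality the $p$-th power of the remainder is at most $CQ^{-p}G^{-1}\sum s_l^p$. This is within the bound \eqref{goal}.

The frequencies of $\Psi$ are $cN$-separated. So the integral of $|\Psi|^2$ over any real interval of length $1/N$ is at most $CN^{-1}\sum|c_l|^2$, for arbitrary coefficients $c_l$, see \cite{MV}. The same holds on horizontal lines with $|\Im\mu|\le2/N'$, since this shift multiplies the coefficients by bounded factors.

Let $\ell$ be a horizontal section of $W^*$. Its length lies between $1/(Q^2N)$ and $1/N$. Thus
$$
\frac1{|\ell|}\int_\ell|\Psi|^2\le CQ^2\sum_l|c_l|^2,\qquad\sup_\ell|\Psi|\le C\sum_l|c_l| .
$$
Let $p'=p/(p-1)$. By the Riesz--Thorin theorem, the normalized $L^{p'}(\ell)$ norm of $\Psi$ is at most $CQ^{2/p'}(\sum|c_l|^p)^{1/p}$. Since $p\le p'$, we get
\begin{equation}\label{HY}
\frac1{|\ell|}\int_\ell|\Psi|^p\le CQ^{2(p-1)}\sum_ls_l^p .
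\end{equation}

The function $|\Psi|^p$ is subharmonic, so its supremum over $\O_{I'}$ is at most $C$ times its mean over the doubled disc. The $Q$ doubled discs lie in $W^*$ and have bounded overlap. The area of $W^*$ is at most $CQ$ times the area of one of them. Hence \eqref{HY} gives
$$
\frac1Q\sum_{I'\subset W}\sup_{\O_{I'}}\Big|\frac\Psi G\Big|^p
\le CG^{1-p}Q^{2(p-1)}\cdot\frac1G\sum_ls_l^p=CQ^{1-p}\cdot\frac1G\sum_ls_l^p .
$$
Together with \eqref{frozen} this proves \eqref{goal}. \hfill$\Box$

\end{document}
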